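\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Fr}{\on{Fr}}
\newcommand{\tr}{\on{tr}}
\newcommand{\id}{\on{id}}
\newcommand{\st}{\on{st}}
\newcommand{\GL}{\on{GL}}
\newcommand{\SL}{\on{SL}}
\newcommand{\PGL}{\on{PGL}}
\newcommand{\SU}{\on{SU}}
\newcommand{\SO}{\on{SO}}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\USp}{\on{USp}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\D}{\on{D}}
\newcommand{\He}{\on{He}}
\newcommand{\rH}{\on{H}}
\newcommand{\pH}{{}^p{\cal H}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cU}{{\cal U}}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
\newcommand{\Fq}{\mathbb{F}_q}
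\newcommand{\EE}{\mathbb{E}}
\newcommand{\iso}{\;{\widetilde\to}\;}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\begin{document}

\title{On zeros of $L$-functions of cusp forms on $\PGL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $X$ be a curve of genus $g$ over $\Fq$, and let $V$ be a nontrivial irreducible representation of $\SL_n$. Consider the $L$-functions $L(s,\pi,V)$, where $\pi$ runs through all everywhere unramified cuspidal representations of $\PGL_n$ over the function field of $X$.

For $g$ above an explicit bound and $q\to\infty$, we prove that their zeros are distributed as the eigenvalues of a Haar random matrix in $\SU$, $\USp$ or $\SO$, according to the type of $V$. The error term is $O(q^{-1/2})$, and different $V$ are independent up to duality. This is the Katz--Sarnak law for a family that has neither a known parameter variety nor a group law. The monodromy group is obtained by applying averaging functors to a Whittaker sheaf, following an idea of Lysenko.
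\end{abstract}

\centerline{\scshape 1. Introduction}

\medskip\noindent
Katz and Sarnak predicted that the zeros of $L$-functions in a natural family are governed by a compact classical group \cite{KS1,KS2}. Among their basic examples are families consisting of all cusp forms of a given level. The symmetry types expected for general groups are described in \cite{SST}. Over number fields the prediction has been tested by means of trace formulas, which reach only test functions with restricted Fourier support (cf.\ \cite{ILS}).

Over the function field of a curve $X/\Fq$ one expects exact equidistribution as $q\to\infty$. Two kinds of families are understood. If the family is parametrized by a variety, one uses Deligne's equidistribution theorem \cite{De1,KS1}. If it consists of the twists of a fixed object by the characters of a commutative algebraic group, one uses the convolution of perverse sheaves on that group. This second method is due to Katz \cite{Ka} and was extended by Forey, Fres\'an and Kowalski \cite{FFK}. For families of cusp forms with $q$ growing, Sawin and Templier \cite{ST} studied the Hecke eigenvalues at fixed places.

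As an example, take $\PGL_2$. An unramified cuspidal $\pi$ with geometrically irreducible parameter has $L(s,\pi)=\det(1-q^{1/2-s}\Theta_\pi)$ for some $\Theta_\pi\in\SO(4g-4)$. These $\pi$ were counted by Drinfeld \cite{Dr}, and in higher rank by Yu \cite{Yu}. Their number resembles the number of points of a variety, but no such variety is known (cf.\ \cite{De2}). As the central character is fixed, there is no family of twists either. The Petersson formula gives the mean values of polynomials of degree less than $4g-4$ in the eigenvalues of $\Theta_\pi$, whereas equidistribution requires all degrees. To our knowledge, it has not been proved for the family of all cusp forms of a given level on any semisimple group.

We prove it here for $\PGL_n$ and for all Langlands $L$-functions $L(s,\pi,V)$ (Theorem~\ref{Th}). The theorem concerns unramified forms and the limit $q\to\infty$, and the genus must exceed a bound depending on $n$ and $V$. In the example above the bound is $g\ge 5$. We claim nothing for fixed $q$ or for ramified forms.

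The starting point is Lysenko's paper \cite{Ly}. He extends the averaging functors of Laumon and of \cite{FGV} to other groups and representations, and applies them to the Whittaker sheaf on $\Bun_G$. A normalized Hecke eigensheaf pairs with the Whittaker sheaf to a line. Hence it pairs with the averaged sheaf to a tensor construction on the cohomology of $X$ (\cite{Ly}, 2.5--2.8). Lysenko proposes to isolate a single eigensheaf in this way. We keep all the averaged sheaves and regard each eigensheaf as a fibre functor on them, which produces the missing monodromy group. The Tannakian point of view and our use of the hard Lefschetz theorem are modelled on the commutative theory \cite{GL,Ka,KW}. Recognizing a group from a few moments is an idea of Larsen, which we use in the form proved in \cite{GT}.

Section~2 contains the theorem and the propositions on which it rests. These are proved in Section~3. In Section~4 we construct the monodromy group, compute it and deduce the theorem. Examples are collected in the appendix.

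\bigskip
\centerline{\scshape 2. Statements}

\bigskip\noindent
2.1 {\scshape Notation\ } Let $X$ be a smooth projective geometrically connected curve of genus $g\ge 2$ over $\Fq$. Write $F$ for its function field, $\mathbb A$ for the adeles and $\Omega$ for the canonical bundle. Fix $\ell\in\{2,3\}$ prime to $q$ and an isomorphism $\Qlb\iso\mathbb C$. Half Tate twists are defined by $q^{1/2}>0$. Cohomology groups and $\Hom$'s of sheaves are taken over $\bar{\mathbb F}_q$, and $\Fr$ is the geometric Frobenius.

Let $n\ge 2$, $G=\PGL_n$ and $\check G=\SL_n$. Let $T,N\subset G$ be the diagonal torus and the upper unipotent subgroup. Write $\st$ and $\Ad$ for the standard and adjoint representations of $\check G$. For a dominant weight $\lambda=(\lambda_1\ge\ldots\ge\lambda_n)$ and the irreducible representation $V^\lambda$ put
$$
\|V^\lambda\|=\|\lambda\|=\max_{0<i<n}\Big(\lambda_1+\ldots+\lambda_i-\frac in(\lambda_1+\ldots+\lambda_n)\Big).
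$$
Thus $\|V^*\|=\|V\|$, $\|\st\|=1-\frac1n$ and $\|\Ad\|=1$.

Let $\D(\Bun_G)$ consist of the complexes that are bounded and constructible on each open substack of finite type. For $\cF$ defined over $\Fq$ write $t_\cF$ for its trace function. In the scalar product on $L^2=L^2(\Bun_G(\Fq))$ a point $y$ has mass $|\Aut(y)(\Fq)|^{-1}$.

For a finite set $I$ and $V\in\Rep(\check G^I)$, the geometric Satake equivalence gives a Hecke functor
$$
\He_V:\D(\Bun_G)\to\D(X^I\times\Bun_G)
$$
(cf.\ \cite{BG,MV}). The trivial representation gives $\cF\mapsto\Qlb\boxtimes\cF$. These functors are natural in $V$. They are compatible with composition and with the maps $X^J\to X^I$ induced by maps $I\to J$.

For a closed point $x$ and $V\in\Rep(\check G)$ let $T_{V,x}$ be the corresponding operator on $L^2$. Its adjoint is $T_{V^*,x}$. It differs from the classical operator by a sign. The effect of this sign is to twist all parameters by $(-1)^{(n-1)\deg}$, which only permutes the families below.

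Let $\cC$ be the set of isomorphism classes of irreducible local systems $E$ of rank $n$ on $X$ with trivial determinant. By Lafforgue \cite{Laf} they are pure of weight $0$, and they correspond bijectively to the unramified cuspidal representations $\pi$ of $G(\mathbb A)$. The function $L(s,\pi,V)$ is the $L$-function of the associated local system $V_E$. Let $f_E\in L^2$ be a spherical vector of norm one in $\pi$.

\bigskip\noindent
2.2 {\scshape The family\ }

\begin{Def} A collection $V_1,\ldots,V_t$ of nontrivial irreducible representations of $\check G$ is {\it admissible} if
\begin{itemize}
\item for $i\ne j$ the representation $V_i$ is isomorphic neither to $V_j$ nor to $V_j^*$;
\item $g>n^2$;
\item $g-1>\|V_i\|\cdot\max(4,\dim V_i)$ for all $i$.
\end{itemize}
\end{Def}

Fix such a collection. The $V_i$ and their duals will be called {\it letters}. A self-dual letter is identified with its dual once and for all. In all estimates $q$ is assumed large. The implied constants depend only on $g$, $n$, the $V_i$, and the test function or word in the statement. They do not depend on $X$ or $q$.

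\begin{Def} Call $E\in\cC$ {\it regular} if it is geometrically irreducible and $\rH^0(X,V_{i,E})=0$ for all $i$. Let $\cC^0\subset\cC$ be the set of regular elements.
\end{Def}

For $E\in\cC^0$ and a letter $V$, the local system $V_E$ is geometrically semisimple, so it has cohomology in degree $1$ only. Put
$$
H_{V,E}=\rH^1(X,V_E)(\tfrac12),\qquad N_V=\dim H_{V,E}=(2g-2)\dim V .
$$
The eigenvalues of $\Fr$ on $H_{V,E}$ have modulus one \cite{De1}. They define a conjugacy class $\Theta_{V,E}$ in $\on{U}(N_V)$, and
$$
L(s,\pi,V)=\det(1-q^{1/2-s}\Theta_{V,E}).
$$
Since $V_E$ is unramified with trivial determinant, the product formula for $\varepsilon$-factors (\cite{La}, 3.2.1.1) gives $\det\Theta_{V,E}=1$. If $V$ is self-dual, $\Fr$ preserves the cup product on $H_{V,E}$. So $\Theta_{V,E}$ meets the group
$$
K_V=\begin{cases}\SU(N_V)&\text{if $V$ is not self-dual,}\\ \USp(N_V)&\text{if $V$ is orthogonal,}\\ \SO(N_V)&\text{if $V$ is symplectic.}\end{cases}
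$$
Put $K=\prod_iK_{V_i}$ and $\Theta_E=(\Theta_{V_i,E})_i$. All Haar measures on compact groups have mass one.

\begin{Th}\label{Th}
The set $\cC^0$ is nonempty for large $q$, and $|\cC^0|/|\cC|=1-O(q^{-1})$. For every character $\varphi$ of a finite-dimensional representation of $\prod_i\on{U}(N_{V_i})$,
$$
\frac1{|\cC^0|}\sum_{E\in\cC^0}\varphi(\Theta_E)=\int_K\varphi(u)\,du+O(q^{-1/2}).
$$
\end{Th}

Characters span a dense subspace of the continuous class functions, and proper real algebraic subsets of $K$ have measure zero. This gives the following.

\begin{Cor} Along any sequence of curves of genus $g$ over finite fields with $q\to\infty$, the classes $\Theta_E$ become equidistributed for the image of the Haar measure of $K$. In particular:
\begin{itemize}
\item all joint moments of the values $L(\frac12,\pi,V_i)$ and their conjugates, taken over $\cC^0$, tend to the corresponding moments of the $\det(1-u_i)$, $u\in K$;
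\item for a proportion of $\pi$ tending to one, $\prod_iL(s,\pi,V_i)$ has only simple zeros and does not vanish at $s=\frac12$. \hfill$\square$
\end{itemize}
\end{Cor}

Letting $g\to\infty$ afterwards, one obtains the spacing laws and the laws of low-lying zeros computed for the classical groups in \cite{KS1}.

\bigskip\noindent
2.3 {\scshape The Whittaker point\ } For a vector bundle $M$ of rank $n$, let $\mu_1\ge\ldots\ge\mu_n$ be its Harder--Narasimhan slopes, counted with multiplicity. The polygon $p_M(i)=\mu_1+\ldots+\mu_i-\frac in\deg M$ depends only on the associated $G$-bundle. Put
$$
M_0=\Omega^{n-1}\oplus\ldots\oplus\Omega\oplus{\cal O},
$$
and let $b\in\Bun_G(\Fq)$ be its image. Let $\cU\subset\Bun_G$ be the open substack of finite type given by $p_M\le p_{M_0}$.

\begin{Lm}\label{Lm_U}
Cusp forms and the stalks of cuspidal complexes vanish outside $\cU$. The point $b$ is closed in $\cU$, and $\Aut(b)=T\ltimes U$ with $U$ connected and unipotent.
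\end{Lm}

Let $\delta\in L^2$ be the positive unit vector supported at $b$, and put $w_E=|\la\delta,f_E\ra|^2$. Let $\Pi$ be the orthogonal projection onto the span of the $f_E$ with $E\in\cC^0$. Let $Z_1,\ldots,Z_t$ be independent standard Gaussian variables, where $Z_i$ is real if $V_i$ is self-dual and complex otherwise.

\begin{Pp}\label{Pp_low}
1) One has $\|\delta-\Pi\delta\|=O(q^{-1/2})$.\\
2) One has $|\cC-\cC^0|=O(q^{-1})|\cC^0|$ and $\sum_{E\in\cC^0}\big|w_E-|\cC^0|^{-1}\big|=O(q^{-1/2})$.\\
3) For $k\le4$ and any indices $i_1,\ldots,i_k$, as $q\to\infty$,
$$
\frac1{|\cC^0|}\sum_{E\in\cC^0}\ \prod_{j=1}^k|\tr\Theta_{V_{i_j},E}|^2\le\EE\prod_{j=1}^k|Z_{i_j}|^2+o(1).
$$
\end{Pp}

The lemma and the proposition are proved in 3.1--3.3.

\bigskip\noindent
2.4 {\scshape Averaging functors\ } For a letter $V$ put
$$
\Av_V(\cF)=\on{pr}_!\He_V(\cF)[1](\tfrac12),
$$
where $\on{pr}:X\times\Bun_G\to\Bun_G$ is the projection. This is the functor $\Av^1_W$ of (\cite{Ly}, 2.5) with $W$ trivial and with $V$ in place of the minuscule representation.

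Let $A$ be the intersection cohomology sheaf of the closure of $b$, normalized to have weight $0$. It serves as a pure substitute for the Whittaker sheaf (cf.\ Lemma~\ref{Lm_P}). For a word $w=(V^1,\ldots,V^d)$ in the letters put
$$
A_w=\Av_{V^1}\cdots\Av_{V^d}(A),\qquad B_w=\pH^0(A_w)|_{\cU},\qquad H_{w,E}=H_{V^1,E}\otimes\ldots\otimes H_{V^d,E}.
$$
Here $\pH^i$ denotes perverse cohomology.

The complex $A_w$ is the direct image along $X^d$ of $\He_{V^1\boxtimes\ldots\boxtimes V^d}(A)[d](\frac d2)$. So a permutation $s\in S_d$ gives an isomorphism $A_w\iso A_{sw}$, which we multiply by the sign of $s$. There are also morphisms of functors
$$
\epsilon:\Av_{V^*}\Av_V\to\id,\qquad\eta:\id\to\Av_{V^*}\Av_V .
$$
To define them, let $\Delta:X\to X^2$ be the diagonal. Then $\epsilon$ is composed of $\Qlb\to\Delta_*\Qlb$, the evaluation $V^*\otimes V\to\Qlb$ and the trace $\RG(X,\Qlb)[2](1)\to\Qlb$. Dually, $\eta$ is composed of $\Qlb\to\RG(X,\Qlb)$, the coevaluation and the Gysin map $\Delta_*\Qlb\to\Qlb[2](1)$. All these morphisms are defined over $\Fq$.

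\begin{Pp}\label{Pp_Phi}
For each $E\in\cC^0$ there is a triangulated functor $\Phi_E$ from $\D(\Bun_G\otimes\bar{\mathbb F}_q)$ to complexes of vector spaces, compatible with Frobenius structures, with the following properties.\\
1) It factors through the restriction to $\cU$, and $\Phi_E(A)$ has total dimension one.\\
2) For each letter $V$ one has $\Phi_E(\Av_V\cF)\iso H_{V,E}\otimes\Phi_E(\cF)$, naturally in $\cF$. Under these isomorphisms, permutations of letters become permutations of tensor factors. Up to sign, $\epsilon$ and $\eta$ become the Poincar\'e pairing and its dual tensor.\\
3) There is $\kappa_E\ne0$ such that $\tr(\Fr,\Phi_E(\cF))=\kappa_E\la t_\cF,f_E\ra$ for all $\cF$ defined over $\Fq$.
\end{Pp}

\begin{Pp}\label{Pp_vanish}
The complex $A_w$ is pure of weight $0$. For $E\in\cC^0$ and $i\ne0$ one has $\Phi_E(\pH^iA_w)=0$. Hence the truncation maps give a canonical isomorphism $\Phi_E(B_w)\iso H_{w,E}\otimes\Phi_E(A)$.
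\end{Pp}

Let $B\subset B_w$ be a perverse subsheaf defined over $\Fq$. Geometrically it is a direct summand. So $\Phi_E(B)=H_{B,E}\otimes\Phi_E(A)$ for a Frobenius stable subspace $H_{B,E}\subset H_{w,E}$.

\begin{Pp}\label{Pp_mean}
For any such $B$, with $\Hom$ taken on $\cU$,
$$
\frac1{|\cC^0|}\sum_{E\in\cC^0}\tr(\Fr,H_{B,E})=\tr(\Fr,\Hom(A,B))+O(q^{-1/2}).
$$
\end{Pp}

These three propositions are proved in 3.4--3.6.

\bigskip\noindent
2.5 {\scshape Outline of the argument\ } For a long word $w$ the function $t_{A_w}$ can be very large, because Hecke operators have large eigenvalues on the noncuspidal spectrum. Proposition~\ref{Pp_vanish} says that the large part is invisible to every regular cusp form. What remains is a perverse sheaf of weight $0$, whose trace function has bounded norm. Every moment of the family is then governed by the multiplicity of $A$ in such a sheaf. In Section~4 we show that these multiplicities are the dimensions of invariants of a reductive group. The moments in Proposition~\ref{Pp_low} suffice to identify it.

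\bigskip\bigskip
\centerline{\scshape 3. Proofs of the propositions}

\bigskip\noindent
3.1 {\it Proof of Lemma~\ref{Lm_U}.} Let $M$ lie outside $\cU$. The function $p_M-p_{M_0}$ vanishes at $0$ and $n$ and takes a positive value, so it is not convex. Hence $\mu_i-\mu_{i+1}>2g-2$ for some $i$. Let $M'$ be the term of rank $i$ of the Harder--Narasimhan filtration. Then
$$
\on{Ext}^1(M/M',M')=\Hom(M',(M/M')\otimes\Omega)^*=0 .
$$
So the constant term at $(M',M/M')$ is the value, or the stalk, at $M$, up to a nonzero factor or a shift and twist. This proves the first assertion.

Let $\Bun_N^\Omega$ be the stack of bundles $M$ with a complete flag $(M^i)$ and isomorphisms $M^i/M^{i-1}\iso\Omega^{n-i}$. The flag is the Harder--Narasimhan filtration. So $\Bun_N^\Omega/T$ is closed in the stratum $p_M=p_{M_0}$, which is closed in $\cU$. The classes $e_i\in\rH^1(X,\Omega)$ of the extensions $M^{i+1}/M^{i-1}$ define a map
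$$
e:\Bun_N^\Omega\to\mathbf A^{n-1}.
$$
It is $T$-equivariant, where $T$ acts on the target by the simple roots. Since $\rH^1(X,\Omega^j)=0$ for $j\ge2$, each fibre of $e$ is the classifying stack of a connected unipotent group of dimension $\sum_{i<j}h^0(\Omega^{j-i})$. The point $b$ corresponds to $e=0$. The lemma follows. \hfill$\square$

\bigskip\noindent
3.2 Let $D=\sum\lambda_xx$ be a divisor with values in the dominant weights of $\check G$. The operators $T_D=\prod_xT_{V^{\lambda_x},x}$ come from a basis of the unramified Hecke algebra. Say that an element $h$ of this algebra has {\it size} $\le s$ if it involves only those $T_D$ with $\sum\deg(x)\|\lambda_x\|\le s$.

We regard $h$ as a function of a collection $(u_x)$ of elements of $\SU(n)$, so that $T_D=\prod_x\tr(u_x,V^{\lambda_x})$. Let $\EE(h)$ be its mean for independent Haar distributed $u_x$. Inspection of weights shows that size is subadditive in products and is preserved by complex conjugation. It also shows that $\tr(u_x^k,V)$ has size $\le k\deg(x)\|V\|$.

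Lift $D$ to an $n$-tuple of divisors $(D_1,\ldots,D_n)$. Let $t_D\in T(\mathbb A)$ represent the $T$-bundle $(\Omega^{n-i}(-D_i))_i$, trivialized generically by a fixed rational $1$-form. This form and a nontrivial character $\psi$ of $\Fq$ define a nondegenerate character $\Psi$ of $N(F)\backslash N(\mathbb A)$. Let $W_D$ be the spherical $(N(\mathbb A),\Psi)$-equivariant function on $G(\mathbb A)$ that is supported on the double coset of $t_D$ and equals $1$ at $t_D$. Define the Poincar\'e series
$$
P_D(y)=\sum_{\gamma\in N(F)\backslash G(F)}W_D(\gamma y),\qquad P=P_0/\|P_0\| .
$$
They have finite support in $\Bun_G(\Fq)$.

\begin{Lm}\label{Lm_P}
1) One has $\|P-\delta\|=O(q^{-1/2})$.\\
2) If $h$ has size $<2g-2$, then $\la hP,P\ra=\EE(h)$.
\end{Lm}

\begin{proof}
1) The function $P_0$ is supported on $\Bun_N^\Omega/T$. Its value at the bundle with coordinates $e\in\Fq^{n-1}$ is
$$
\sum_{z\in(\Fq^*)^{n-1}}\psi\Big(\sum z_ie_i\Big)=\prod_i(q\cdot 1_{e_i=0}-1).
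$$
By 3.1, the measure on this stratum is the image of a uniform measure on $\Fq^{n-1}$. Hence $\la P,\delta\ra=(1-q^{-1})^{(n-1)/2}$.

2) This is the diagonal range of the Petersson formula. We must show that $\la T_DP_0,P_0\ra=0$ for $D\ne0$ of size $<2g-2$. By the Shintani--Casselman--Shalika formula, in the form given in \cite{FGKV}, $T_DW_0$ is proportional to $W_{D}$. (Depending on conventions, $D$ is replaced here by its dual, which has the same size.) So it suffices to treat $\la P_D,P_0\ra$. By unfolding, this is proportional to
$$
\int_{N(F)\backslash N(\mathbb A)}\ \sum_{\gamma\in N(F)\backslash G(F)}W_D(\gamma ut_0)\,\overline{\Psi(u)}\,du .
$$

Suppose that $W_D(\gamma ut_0)\neq0$. The bundle $M$ defined by $ut_0$ has a flag $(M^i)$ with quotients $\Omega^{n-i}$. The element $\gamma$ provides a second flag $(\tilde M^i)$, with quotients $\Omega^{n-i}(-D_i)\otimes L$ for some line bundle $L$. Comparing total degrees gives $\deg L=\frac1n\sum\deg D_j$. Therefore
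$$
\deg M^i-\deg\tilde M^i=\sum_{j\le i}\deg D_j-\frac in\sum_j\deg D_j<2g-2 .
$$
The bundle $\wedge^iM/\wedge^iM^i$ is filtered by line bundles of degree at most $\deg M^i-(2g-2)$. So $\wedge^i\tilde M^i$ maps to it by zero, and $\tilde M^i=M^i$ for all $i$.

Thus only $\gamma\in T(F)$ contribute. For such $\gamma$ the integral vanishes unless $\gamma$ fixes $\Psi$. As $G$ is adjoint, this forces $\gamma=1$. Finally, $W_D(t_0)=0$ for $D\ne0$.
\end{proof}

\noindent
3.3 {\it Proof of Proposition~\ref{Pp_low}.} Let $\nu$ be the spectral measure of the unit vector $P$ for the Hecke algebra. We use the spectral decomposition \cite{MW1}, the description of the residual spectrum \cite{MW2} and \cite{Laf}. They show that $\nu$ is carried by the characters attached to Weil local systems of rank $n$ with trivial determinant of the form
$$
E=\bigoplus_jE_j\otimes\Big(\Qlb(\tfrac{d_j-1}2)\oplus\Qlb(\tfrac{d_j-3}2)\oplus\ldots\oplus\Qlb(\tfrac{1-d_j}2)\Big),
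$$
where the $E_j$ are irreducible and pure of weight $0$. By multiplicity one, $E\in\cC$ has mass $\nu(E)=|\la P,f_E\ra|^2$.

Let $V\in\{\Ad,V_1,\ldots,V_t\}$ and $1\le r\le\dim V$. Consider the element
$$
S_{V,r}=\sum_{\deg x\,\mid\, r}\deg(x)\,\tr(u_x^{r/\deg x},V)
$$
of the Hecke algebra. Its value at $E$ is $\tr(\Fr^r,\RG(X,V_E))$. By admissibility, $|S_{V,r}|^2$ has size $\le2r\|V\|<2g-2$. The terms with $\deg x=r$ are bounded, independent and of mean zero, and there are $O(q^{r/2})$ other terms. So Lemma~\ref{Lm_P} gives
\begin{equation}\label{second}
\int|S_{V,r}|^2d\nu=O(q^r).
\end{equation}

Let $E$ be a point of the spectrum not in $\cC^0$. We claim that, for one of these $V$, the highest weight occurring in $\rH^*(X,V_E)$ is at least $2$ and occurs only in $\rH^2$.

If $d=\max d_j>1$, take $V=\Ad$. The part of $\Ad_E$ of highest weight is $\End(E')(1-d)$, where $E'=\oplus_{d_j=d}E_j$. It has nonzero $\rH^2$, of weight $2d$, while $\rH^0$ and $\rH^1$ have smaller weights. If $d=1$, then $E$ is pure of weight $0$. Either $E$ is geometrically reducible and $\rH^2(X,\Ad_E)\ne0$, or some $\rH^2(X,V_{i,E})$ is nonzero. This proves the claim.

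So there are $k$ eigenvalues of maximal modulus $\rho\ge q$, with $1\le k\le\dim V$, all in $\rH^2$. The remaining $O(1)$ eigenvalues have modulus at most $\rho q^{-1/2}$. Among the first $k$ power sums of $k$ numbers of modulus one, at least one has modulus $\ge1$. Otherwise Newton's identities would show that their product has modulus $<1$. Hence $|S_{V,r}(E)|\ge\frac12q^r$ for some $r\le\dim V$. By (\ref{second}), the complement of $\cC^0$ has measure $O(q^{-1})$. That is, $\|P-\Pi P\|^2=O(q^{-1})$, and 1) follows from Lemma~\ref{Lm_P}.

The number $\la f_E,P\ra$ is the first Whittaker coefficient of $f_E$, up to a factor independent of $E$. The Rankin--Selberg formula for the Petersson norm (\cite{JS}, \S4) gives
$$
\nu(E)=C\cdot L(1,\Ad_E)^{-1},\qquad E\in\cC,
$$
with $C>0$ independent of $E$. Let $k$ be the number of geometric constituents of $E$. They are pairwise distinct and permuted cyclically by $\Fr$. So the eigenvalues of $\Fr$ on $\rH^0(X,\Ad_E)$ are the $k$-th roots of unity other than $1$. By purity, $L(1,\Ad_E)=k^{-1}(1+O(q^{-1/2}))$. Summing over $\cC^0$ gives $C=(1+O(q^{-1/2}))|\cC^0|^{-1}$. Summing over $\cC-\cC^0$ then gives the first bound in 2). The second bound follows, since $\sum_E|w_E-\nu(E)|\le2\|P-\delta\|$.

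For 3), put $h_i=q^{-1/2}S_{V_i,1}$, so that $h_i(E)=-\tr\Theta_{V_i,E}$ on $\cC^0$. The element $h=\prod_j|h_{i_j}|^2$ is nonnegative on the spectrum and has size $\le8\max\|V_i\|<2g-2$. Hence
$$
\sum_{E\in\cC^0}\nu(E)h(E)\le\EE(h).
$$
The characters of the distinct letters are orthonormal and have mean zero, and $|X(\Fq)|\sim q$. By the central limit theorem for bounded variables, the moments of $(h_i)$ tend to those of $(Z_i)$. \hfill$\square$

\bigskip\noindent
3.4 {\it Proof of Proposition~\ref{Pp_Phi}.} Apply the geometric Langlands correspondence for $\GL_n$ to $E^*$ (\cite{FGV}, Sections 1, 7, 9, and \cite{Ga}). It gives a perverse sheaf $\cK$ on the stack $\Bun_n$ of vector bundles, defined over $\Fq$, with the following properties.
\begin{itemize}
\item It is cuspidal, and geometrically irreducible on each connected component.
\item There is an isomorphism $\He_{\st}(\cK)\iso E^*\boxtimes\cK$ whose second iterate is $S_2$-equivariant.
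\item Its inverse image on the stack $\Bun'_n$ of pairs $(M,\Omega^{n-1}\hookrightarrow M)$ is Laumon's complex, up to a shift and twist. In degree $\deg M_0$, this complex is the $!$-direct image under $\Bun_N^\Omega\to\Bun'_n$ of the Artin--Schreier sheaf ${\cal L}_\psi(e_1+\ldots+e_{n-1})$.
\end{itemize}

We recall how to pass to $G$. By Schur--Weyl duality, the Hecke isomorphism extends to all polynomial representations of $\GL_n^I$, with the compatibilities of 2.1. For the determinant it says that the inverse image of $\cK$ under $(x,M)\mapsto M(x)$ is $\Qlb\boxtimes\cK$. By iteration and symmetry, the same holds for $(D,M)\mapsto M(D)$ with $D\in X^{(r)}$. For large $r$, the map from $X^{(r)}$ to the Picard stack in degree $r$ is smooth and surjective with connected fibres. So $\cK$ is invariant under tensoring by line bundles.

Each component of $\Bun_n$ is a torsor over a component of $\Bun_G$ under the connected Picard stack of degree $0$. Therefore $\cK$ descends to a perverse sheaf $\cK_E$ on $\Bun_G$, together with its Hecke isomorphisms. The isomorphism for the determinant is now a scalar on each component. These scalars are equal, because this isomorphism commutes with the one for $\st$. Rescaling the latter on one component makes them equal to $1$. Then $\cK_E$ is an eigensheaf for all representations of the groups $\check G^I$.

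Put
$$
\Phi_E(\cF)=\RG_c(\Bun_G,\cF\otimes\cK_E).
$$
By Lemma~\ref{Lm_U} this depends only on $\cF|_\cU$. The transpose of $\He_V$ is the Hecke functor for the twist of $V$ by the Chevalley involution. So base change and the projection formula give, for $V\in\Rep(\check G^I)$,
$$
(\on{pr}_{X^I})_!(\He_V(\cF)\otimes\cK_E)\iso V_E\otimes\Phi_E(\cF),
$$
with the same compatibilities. Taking cohomology over $X^I$ gives 2). The sign inserted in 2.4 cancels the Koszul sign on tensor products of the groups $\rH^1$.

The automorphism group of the pair $(M_0,\Omega^{n-1}\hookrightarrow M_0)$ maps isomorphically onto $\Aut(b)$. The preimage of this point in $\Bun_N^\Omega$ is $e^{-1}(0)=BU$. So the restriction of $\cK_E$ to $B\Aut(b)$ is a shift and twist of the $!$-direct image of the constant sheaf on $BU$. As $b$ is closed in $\cU$, it follows that $\Phi_E(A)$ is a shift and twist of $\RG_c(BU,\Qlb)$. This is one-dimensional, which proves 1).

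By the trace formula for stacks \cite{Su1}, $\tr(\Fr,\Phi_E(\cF))$ is the integral of $t_\cF\, t_{\cK_E}$. Taking $\cF=A$ shows that $t_{\cK_E}\ne0$. This function is a cuspidal eigenform with parameter $E^*$, so it is a multiple of $\bar f_E$. This proves 3). \hfill$\square$

\bigskip\noindent
3.5 {\it Proof of Proposition~\ref{Pp_vanish}.} Consider the stack of chains of $d$ modifications bounded by the highest weights of the letters of $w$. It carries the twisted product of $A$ with the Satake sheaves. After the shift and twist $[d](\frac d2)$, this is a pure perverse sheaf of weight $0$. The complex $A_w$ is its direct image under the projection to the last bundle. This projection is representable and projective, since $X$ is projective.

So $A_w$ is pure of weight $0$. We apply the decomposition theorem and the relative hard Lefschetz theorem (\cite{BBD}, and \cite{Su2} for stacks with affine stabilizers). Geometrically, on each open substack of finite type, they give
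\begin{equation}\label{dec}
A_w\iso\bigoplus_i\pH^i(A_w)[-i],\qquad\pH^{-i}(A_w)\iso\pH^i(A_w),
\end{equation}
and the $\pH^i(A_w)$ are semisimple.

By Proposition~\ref{Pp_Phi}, $\Phi_E(A_w)=H_{w,E}\otimes\Phi_E(A)$ is concentrated in a single degree $d_0$. By the first isomorphism in (\ref{dec}), $\Phi_E(\pH^iA_w)$ is concentrated in degree $d_0-i$. By the second, it is also concentrated in degree $d_0+i$. So it vanishes for $i\ne0$. \hfill$\square$

\bigskip\noindent
3.6 The next lemma makes our estimates uniform. For a fixed curve and the extensions of its ground field it is clear.

\begin{Lm}\label{Lm_unif}
Given $w$, there is a stratification of $\cU$ over $\Fq$ by equidimensional substacks $Z$ with $\sum_Z|Z(\Fq)|\,q^{-\dim Z}=O(1)$, along which the cohomology sheaves of $A_w$ are lisse of total rank $O(1)$. Points are counted with their masses.
\end{Lm}

\begin{proof}
All curves of genus $g$ over finite fields of characteristic $\ne\ell$ are fibres of one family over a scheme $S$ of finite type over $\mathbb Z[1/\ell]$, namely the family of tricanonical curves. The complex $A_w|_\cU$ depends only on the restriction of $A$ to an open substack given by a fixed bound on the polygon. These open substacks form a stack of finite type over $S$.

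Apply generic base change (\cite{KL}, \S3) to the direct images that define an intermediate extension. After a finite stratification of $S$, the sheaves $A$ become, geometrically, the fibres of one constructible complex. Each letter is a summand of a tensor power of $\st$. The functor $\He_{\st}$ is given by inverse image and proper direct image along a correspondence defined over $S$. So $A_w|_\cU$ is geometrically a summand of a fibre of one constructible complex.

Choose a stratification adapted to this complex. Refine it so that the strata are quotients of schemes by general linear groups and have equidimensional fibres over $S$. The required bound is then the usual uniform bound for the number of points of the fibres of a morphism of finite type.
\end{proof}

\noindent
{\it Proof of Proposition~\ref{Pp_mean}.} The sheaf $B$ is perverse and pure of weight $0$, and it is geometrically a summand of $A_w|_\cU$. On a stratum $Z$ of Lemma~\ref{Lm_unif}, its cohomology sheaves are therefore lisse, lie in degrees $\le-\dim Z$, and have weights $\le-\dim Z$. Hence $t_B=O(q^{-\dim Z/2})$ on $Z$, and
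\begin{equation}\label{norm}
\|t_B\|=O(1).
\end{equation}

Put $a=\dim\Aut(b)$. Then $|t_A(b)|=q^{a/2}$ and $|\Aut(b)(\Fq)|=q^a(1-q^{-1})^{n-1}$. So on $\cU$ we have $t_A=c\,\delta$ with $|c|=1+O(q^{-1})$. By Proposition~\ref{Pp_Phi}, 3),
$$
\la t_B,f_E\ra=c\,\tr(\Fr,H_{B,E})\,\la\delta,f_E\ra,\qquad E\in\cC^0 .
$$
Multiply by $\la f_E,\delta\ra$ and sum. Using (\ref{norm}) and Proposition~\ref{Pp_low}, 1), we get
$$
c\sum_{E\in\cC^0}w_E\tr(\Fr,H_{B,E})=\la t_B,\Pi\delta\ra=\la t_B,\delta\ra+O(q^{-1/2}).
$$

Write $B=(A\otimes\Hom(A,B))\oplus B'$, where $B'$ is the sum of the other geometric isotypic components. Since $\Aut(b)$ is connected, $A$ is the only simple perverse sheaf on $\cU$ supported at $b$. So the stalk of $B'$ at $b$ lies in degrees $\le a-1$, and $t_{B'}(b)=O(q^{(a-1)/2})$. It follows that
$$
\la t_B,\delta\ra=c\,\tr(\Fr,\Hom(A,B))+O(q^{-1/2}).
$$
Finally, $|\tr(\Fr,H_{B,E})|\le\dim H_{w,E}=O(1)$. So Proposition~\ref{Pp_low}, 2) allows us to replace $w_E$ by $|\cC^0|^{-1}$. \hfill$\square$

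\bigskip\bigskip
\centerline{\scshape 4. The monodromy group}

\bigskip\noindent
4.1 Fix $X$. The sheaves $A_w$ are compatible with extension of the ground field. By Proposition~\ref{Pp_low}, there is a regular local system over some finite extension of $\Fq$. Fix one, and write $\Phi$, $H_w$ and $H_i=H_{V_i}$ for the objects attached to it.

\begin{Pp}\label{Pp_group}
There is a reductive subgroup $R\subset\prod_i\GL(H_i)$ such that, for every word $w$, the functor $\Phi$ induces an isomorphism
$$
\Hom(A,B_w)\iso H_w^R .
$$
Here $R$ acts on $H_{V_i^*}=H_i^*$ by duality. If $V_i$ is self-dual, $R$ preserves the cup product on $H_i$.
\end{Pp}

\begin{proof}
Let $\cU'\supset\cU$ be an open substack of finite type. Since $\Phi(A)$ is one-dimensional, $\Phi$ gives a map
$$
\Hom_{\D(\cU')}(A_w,A_{w'})\to\Hom(H_w,H_{w'}).
$$
Denote its image by $\cT(w,w')$.

Let $\Sigma$ be the set of isomorphism classes of simple perverse sheaves $Q$ on $\cU'$ with $\Phi(Q)\ne0$. Put $m_{Q,w}=\Hom(Q,\pH^0A_w)$. By (\ref{dec}) and Proposition~\ref{Pp_vanish}, the complex $A_w|_{\cU'}$ is the direct sum of $\oplus_{Q\in\Sigma}\,Q\otimes m_{Q,w}$ and a complex killed by $\Phi$. On direct sums of elements of $\Sigma$ the functor $\Phi$ is faithful. Therefore
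\begin{equation}\label{ss}
\cT(w,w')\iso\bigoplus_{Q\in\Sigma}\Hom(m_{Q,w},m_{Q,w'}),
\end{equation}
compatibly with composition.

Every $Q\in\Sigma$ is the intermediate extension of its restriction to $\cU$. So the dimension of (\ref{ss}) does not depend on $\cU'$. The subspace $\cT(w,w')$ can only decrease as $\cU'$ grows, hence it does not depend on $\cU'$ either.

These subspaces are closed under composition. By Proposition~\ref{Pp_Phi} they contain the permutations of factors, the Poincar\'e pairings and their dual tensors.

They are also closed under tensor product. Indeed, let $u\in\cT(w,w')$ and let $V$ be a letter. Choose $\cU'$ so large that $\Av_V(\cF)|_\cU$ depends only on $\cF|_{\cU'}$, and represent $u$ by a morphism $\tilde u$ over $\cU'$. Then $\Av_V(\tilde u)$ represents $\id_{H_V}\otimes u$. Conjugating by permutations gives $u\otimes\id_{H_V}$. Arbitrary tensor products are obtained by iterating and composing.

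Thus the words and the spaces $\cT(w,w')$ form a rigid symmetric monoidal category. It has a faithful tensor functor to vector spaces, and $\cT(\emptyset,\emptyset)=\Qlb$. By (\ref{ss}), its additive and idempotent completion is semisimple abelian. By Tannaka duality (\cite{DM}, 2.11, 2.20, 2.23), this completion is $\Rep(R)$ for a reductive group $R$ acting faithfully on $\oplus_i H_i$. Since $A\in\Sigma$, formula (\ref{ss}) gives $H_w^R=\cT(\emptyset,w)=\Hom(A,B_w)$.
\end{proof}

\noindent
4.2 Let $G_i$ be $\GL(H_i)$, $\Sp(H_i)$ or $\on{O}(H_i)$, according as $V_i$ is not self-dual, orthogonal or symplectic. Its commutator subgroup $G'_i$ is the complexification of $K_{V_i}$. We have $R\subset\prod G_i$ and $\dim H_i\ge16$.

We need the following theorem of Guralnick and Tiep (\cite{GT}, Theorem~1.4), conjectured by Larsen. {\it Let $H$ be a complex vector space of dimension $>6$. Let $\cal G$ be one of $\GL(H)$, $\Sp(H)$, $\on{O}(H)$, and let $R'\subset\cal G$ be a closed subgroup with reductive identity component. If $\dim\End_{R'}(H^{\otimes4})=\dim\End_{\cal G}(H^{\otimes4})$, then $R'\supset[\cal G,\cal G]$.}

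\begin{Pp}\label{Pp_big}
The group $R$ contains $\prod_iG'_i$.
\end{Pp}

\begin{proof}
Let $w=(V_{i_1},\ldots,V_{i_k})$ with $k\le4$, and let $v$ be the concatenation of $w$ with the dual word. For regular $E$ we have $\tr(\Fr,H_{v,E})=\prod_j|\tr\Theta_{V_{i_j},E}|^2$. Apply Propositions~\ref{Pp_mean} and~\ref{Pp_low}, 3) to the curves $X\otimes\mathbb F_{q^m}$. As $m\to\infty$ we get
$$
\on{Re}\tr(\Fr^m,\Hom(A,B_v))\le\EE\prod_j|Z_{i_j}|^2+o(1).
$$
Both $A$ and $B_v$ are pure of weight $0$, so the eigenvalues of $\Fr$ on $\Hom(A,B_v)$ have modulus one. Along a suitable sequence $m\to\infty$, their $m$-th powers all tend to $1$. By Proposition~\ref{Pp_group},
\begin{equation}\label{bound}
\dim\End_R(H_w)=\dim\Hom(A,B_v)\le\EE\prod_j|Z_{i_j}|^2 .
\end{equation}

Take $w=(V_i,V_i,V_i,V_i)$. The right side is $105$ if $V_i$ is self-dual and $24$ otherwise. By classical invariant theory this is $\dim\End_{G_i}(H_i^{\otimes4})$. So equality holds in (\ref{bound}), and the image of $R$ in $G_i$ contains $G'_i$.

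The Lie algebra of $G'_i$ is simple. So exactly one simple ideal $\mathfrak s_i$ of $\on{Lie}R$ acts nontrivially on $H_i$. It is stable under $R$ and maps isomorphically onto $\on{Lie}G'_i$. Suppose that $\mathfrak s_i=\mathfrak s_j$ for some $i\ne j$. Then both $R$-modules $\End H_i$ and $\End H_j$ contain $\Qlb\oplus\mathfrak s_i$, and
$$
\dim\End_R(H_i\otimes H_j)=\dim\Hom_R(\End H_i,\End H_j)\ge2 .
$$
This contradicts (\ref{bound}), because $\EE|Z_i|^2|Z_j|^2=1$. So the $\mathfrak s_i$ are distinct, and $\on{Lie}R$ contains $\oplus_i\on{Lie}G'_i$.
\end{proof}

\noindent
4.3 {\it Proof of Theorem~\ref{Th}.} The first assertion is contained in Proposition~\ref{Pp_low}.

By Weyl's construction, the restriction of $\varphi$ to $K$ is a sum of characters of representations $Y=Y_1\otimes\ldots\otimes Y_t$ of the following form. The space $Y_i\subset H_i^{\otimes d_i}$ is the image of a Young symmetrizer. If $V_i$ is self-dual, it is moreover intersected with the kernels of all contractions. A nonzero $Y_i$ is irreducible for $G_i$. So either $Y$ is one-dimensional and trivial on $K$, or it has no nonzero $K$-invariants.

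Since $\Theta_E$ meets $K$, a summand of the first kind contributes $1$ to both sides of the theorem. Let $Y$ be of the second kind, and let $w$ be the word in which $V_i$ occurs $d_i$ times. The same symmetrizers and contractions are defined on $B_w$, by means of the permutations and the morphism $\epsilon$ of 2.4. Let $B\subset B_w$ be the intersection of the corresponding image and kernels. It is defined over $\Fq$.

An additive functor preserves kernels and images in a semisimple category. So for every $E\in\cC^0$ the subspace $H_{B,E}\subset H_{w,E}$ is given by the same construction as $Y$. Hence $\tr(\Fr,H_{B,E})$ is the value of the character of $Y$ at $\Theta_E$.

On the other hand, Propositions~\ref{Pp_group} and~\ref{Pp_big} give
$$
\Hom(A,B)\subset Y\cap H_w^R\subset Y^{\prod G'_i}=0 .
$$
By Proposition~\ref{Pp_mean}, the mean of the character of $Y$ over $\cC^0$ is $O(q^{-1/2})$. Its integral over $K$ is zero. The theorem is proved. \hfill$\square$

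\bigskip\bigskip
\centerline{\scshape Appendix. Examples of admissible collections}

\bigskip\noindent
1. {\bf The standard $L$-function, $n=2$.} The representation $\st$ is symplectic and is admissible for $g\ge5$. The group is $\SO(4g-4)$. So for every integer $k\ge1$ the mean of $L(\frac12,\pi)^k$ over $\cC^0$ is
$$
\int_{\SO(4g-4)}\det(1-u)^k\,du+O(q^{-1/2}).
$$

\medskip\noindent
2. {\bf The standard $L$-function, $n\ge3$.} The representation $\st$ is admissible for $g>n^2$. The group is $\SU(n(2g-2))$.

\medskip\noindent
3. {\bf The adjoint $L$-function.} The representation $\Ad$ is orthogonal and is admissible for $g>\max(5,n^2)$. The group is $\USp((n^2-1)(2g-2))$. The space $\rH^1(X,\Ad_E)$ is the tangent space to the deformations of the geometric local system $E$ with fixed determinant. So the theorem describes the distribution of the derivative of Frobenius at its fixed points among local systems.

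\medskip\noindent
4. {\bf Symmetric powers, $n=2$.} One has $\|\on{Sym}^k\st\|=k/2$. The collection $\st,\on{Sym}^2\st,\ldots,\on{Sym}^k\st$ is admissible if $g\ge5$ and $2g-2>k\max(4,k+1)$. The zeros of these $k$ $L$-functions become independent. The group attached to $\on{Sym}^j\st$ is $\SO((j+1)(2g-2))$ for odd $j$ and $\USp((j+1)(2g-2))$ for even $j$.

\end{document}
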